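\documentclass[11pt]{amsart}
\usepackage{amsfonts,amssymb}
\title{On flat conformal structures on finite covers of three-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\newtheorem{rem}{Remark}[section]
\newtheorem{exa}{Example}[section]
\newtheorem{cl}{Claim}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\hyp}{\mathbb{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\numberwithin{equation}{section}

\subjclass{Primary: 57M50; Secondary: 30F40, 53C18.}
\keywords{Flat conformal structure; M\"obius structure; Finite cover; Combination theorem; Peak domain; Quasi-Fuchsian surface; Grafting.}

\begin{document}

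\begin{abstract}
We prove that a closed orientable prime $3$-manifold has a finite cover with a conformally flat metric if and only if it is modelled on neither Nil nor Sol. The new case is that of two hyperbolic pieces glued along a torus by an arbitrary map, which is excluded from Kapovich's existence theorem. Some examples are given.
\end{abstract}

\maketitle

\section{Introduction}
Every surface has a conformally flat metric. In dimension three such a metric amounts to a M\"obius structure, that is, an atlas whose transition maps are M\"obius transformations, and it is an old problem to decide which closed manifolds carry one. Five of the eight model geometries are conformally flat, and Kulkarni \cite{Kul} showed that the property is preserved by connected sums. In the other direction, Goldman \cite{Gol1} showed that no closed Nil or Sol manifold has a M\"obius structure. Gromov--Lawson--Thurston \cite{GLT}, Kuiper \cite{Kui} and Kapovich \cite{Kap1} found such structures on some non-trivial circle bundles over hyperbolic surfaces; see also Luo \cite{Luo}. For irreducible manifolds, the most general existence theorem known to us is the following.

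\begin{thm}[Kapovich \cite{Kap1}]\label{Kapovich}
Let $M$ be a closed Haken $3$-manifold whose fundamental group is not solvable. Suppose that, in the torus decomposition of $M$, no hyperbolic piece is glued to a hyperbolic or a Euclidean piece. Then some finite cover of $M$ has a uniformisable M\"obius structure.
\end{thm}

Kapovich conjectured that, up to finite covers, Nil and Sol summands are the only obstruction to existence. For background we refer to his survey \cite{Kap2}. The difficulty in the excluded case is that the cusps on the two sides of a torus generally have different Euclidean shapes, and passing to a cover does not reduce the difference.

In this paper we settle the existence problem in that case. We show that \emph{a closed orientable prime $3$-manifold has a finite cover with a M\"obius structure if and only if it is modelled on neither Nil nor Sol}, and hence that every closed orientable $3$-manifold without such summands has a conformally flat finite cover. We do not claim that our structures are uniformisable, so the stronger form of the conjecture, which asks for this, is not decided here.

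Part of our construction resembles the Klein--Maskit combination theorem in space of Li, Ohshika and Wang \cite{LOW}. There two groups lie on opposite sides of a hypersurface invariant under their common subgroup. The hypersurface need not be round, parabolic points are controlled by peak domains, and the new quotient is obtained by cutting and pasting the old ones \cite[Theorem 4.2(8)]{LOW}. We also use peak domains, and we cut and paste along hypersurfaces which are only immersed. Into each hyperbolic piece we insert the quotient of the region of discontinuity in $\bar\R^3$ of a quasi-Fuchsian subgroup, with its peak domains removed. The topology and the holonomy do not change, but the boundary tori acquire loops. After a small deformation and a passage to a cover, the holonomies on the two sides of a torus agree. The loops then allow us to join the two sides by an immersed collar built from hemispheres.

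Several ingredients come from elsewhere. The insertion is a three-dimensional form of the grafting of Maskit \cite{Mas} and Goldman \cite{Gol2}. One step in building the collars is the bubbling of Gallo--Kapovich--Marden \cite{GKM}. Dehn surgery was used to match representations of adjacent pieces in finite covers in \cite{Kap1} and \cite{DLW}. Our treatment of Seifert pieces is a variant of the constructions in \cite{GLT,Kap1,Luo}, included because we need particular boundary values. The covers are supplied by the work of Agol, Wise and Przytycki--Wise.

The pieces are constructed in \S3. The main result is Theorem \ref{main}, which is stated and proved in \S4, and examples are given in \S5.

\section{Preliminaries}
\subsection{M\"obius structures}
We write $\bar\R^3=(\C\times\R)\cup\{\infty\}$, with coordinates $(w,t)$, and $\hyp^3=\{t>0\}$. M\"obius transformations are allowed to reverse orientation. The group $PSL_2\C$ acts on $\bar\R^3$ by the Poincar\'e extension. For $\zeta\in\C$ put
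$$D(\zeta)(w,t)=(e^{\zeta}w,\;e^{\re\zeta}t).$$
On the unit sphere $S^2$ we use the longitude $\arg w$ and the latitude $\arcsin t$, and we put $x_\varphi=(\cos\varphi,\sin\varphi)$. Thus $D(i\theta)$ is the rotation through $\theta$ about the poles. Latitude is extended to $\R^3\setminus\{0\}$ so as to be constant on rays. If $\re\eps>0$, then
\begin{equation}\label{flow}
\R\times S^2\longrightarrow\R^3\setminus\{0\},\qquad (s,x)\longmapsto D(s\eps)x
\end{equation}
is a diffeomorphism.

A \emph{M\"obius structure} on a compact $3$-manifold $W$ is given by a representation $\rho$ of $\pi_1W$ in the M\"obius group, the \emph{holonomy}, and a $\rho$-equivariant, locally injective continuous map $\widetilde W\to\bar\R^3$, the \emph{developing map}. We require this map to be a $C^1$ immersion near the boundary. After pulling back the differentiable structure, we may regard it as a $C^1$ immersion everywhere. A $3$-manifold has only one smooth structure up to diffeomorphism, so a closed $3$-manifold has a M\"obius structure exactly when it has a conformally flat metric.

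The \emph{boundary value} of the structure on a torus $T\subset\partial W$ consists of the induced immersion $\widetilde T\to\bar\R^3$ and the restriction of $\rho$ to $\pi_1T$. We consider it up to M\"obius transformations and up to reparametrisations of $T$ isotopic to the identity. The manifold $W$ lies locally on one side of this immersed surface.

\begin{lem}\label{glue}
Let $W$ be cut along disjoint two-sided tori into pieces which have M\"obius structures. Suppose that on each torus the two boundary values coincide and the two pieces lie on opposite sides. Then $W$ has a M\"obius structure, with the given boundary values on $\partial W$.
\end{lem}

\begin{proof}
Change each gluing map by an isotopy, and compose one of the two developing maps with a M\"obius transformation, so that they agree on the lifted torus. Their union is locally injective because the pieces lie on opposite sides. It is equivariant under the group of the torus because the holonomies agree. It therefore gives charts along the torus which are compatible with each other and with the charts of the pieces.
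\end{proof}

The next lemma is the Ehresmann--Thurston principle (see \cite[\S I.1.7]{CEG}) with control of the boundary.

\begin{lem}\label{deform}
Let $W$ be a compact M\"obius manifold with toral boundary and holonomy $\rho$, and let $\rho_n\to\rho$. For each torus $T\subset\partial W$, let $f_n:\widetilde T\to\bar\R^3$ be $\rho_n|\pi_1T$-equivariant maps which converge to the developing map in the $C^1$ sense on compact sets. Then, for large $n$, there is a M\"obius structure on $W$ with holonomy $\rho_n$ and boundary values $f_n$, lying on the corresponding sides.
\end{lem}

\begin{proof}
A $\rho_n$-equivariant map is a section of the flat $\bar\R^3$-bundle defined by $\rho_n$. It is an immersion exactly when the section is transverse to the flat connection. For large $n$ these bundles can be identified with that of $\rho$ so that the connections converge. The developing map is a section $\sigma$, and the $f_n$ are sections over $\partial W$ which converge to $\sigma|\partial W$. Using a cut-off function on a collar, extend them to sections over $W$ which converge to $\sigma$ in the $C^1$ sense. Transversality is an open condition and $W$ is compact, so the lemma follows.
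\end{proof}

\subsection{Torus decompositions and finite covers}
We use the geometrisation theorem freely; see \cite{AFW}. We call a closed oriented irreducible $3$-manifold \emph{prepared} if it has at least one JSJ torus and each JSJ piece is either hyperbolic or a product $F\times S^1$, where $F$ is orientable and has negative Euler characteristic. If two Seifert pieces meet along a torus, their fibres are not parallel there. Every closed orientable irreducible $3$-manifold which is not geometric has a prepared finite cover. Finite covers of prepared manifolds are prepared, with the lifted decomposition.

A finite cover is \emph{$m$-characteristic} if each lift of each JSJ torus $T$ corresponds to the subgroup $mH_1(T)$ of $H_1(T)=\pi_1T$.

\begin{thm}\label{covers}
Let $M$ be prepared. Then the following hold.
\begin{enumerate}
\item {\rm(\cite[Proposition 4.2]{DLW})} Given a finite cover of each JSJ piece, there is $m_0$ such that, for every positive multiple $m$ of $m_0$, the manifold $M$ has an $m$-characteristic finite cover whose pieces factor through the given covers.
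\item {\rm(\cite{PW}, with \cite{Agol})} If $M$ has a hyperbolic piece, then a finite cover of $M$ fibres over the circle.
\end{enumerate}
\end{thm}

\subsection{Hyperbolic pieces}
In this subsection and the next, $N$ is a compact oriented $3$-manifold with non-empty toral boundary whose interior is $\hyp^3/\Gamma$, of finite volume. An \emph{accidental parabolic} of a properly embedded $\pi_1$-injective surface is a loop which is not peripheral in the surface but is parabolic in $\Gamma$.

\begin{thm}\label{facts}
The following hold.
\begin{enumerate}
\item {\rm(\cite{CLR})} Some finite cover of $N$ contains a closed, embedded, two-sided, non-separating surface.
\item {\rm(\cite{Th2})} The Thurston norm on $H^1(N;\R)$ is a norm whose unit ball is a rational polyhedron. The fibred classes are the integral points of the open cones over certain top-dimensional faces. Every non-zero integral class is dual to an oriented properly embedded surface whose components are $\pi_1$-injective and have negative Euler characteristic.
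\item {\rm(\cite{Bon,Th1})} A connected, two-sided, properly embedded, $\pi_1$-injective surface of negative Euler characteristic without accidental parabolics is quasi-Fuchsian, or is a fibre of a fibration over the circle, or cuts $N$ into two twisted $I$-bundles.
\item {\rm(\cite{Wise})} Geometrically finite subgroups of $\Gamma$ are separable.
\end{enumerate}
\end{thm}

For $\eps\neq0$ and $z\in\C$ put
$$J_\eps(w,t)=(1+\eps w,|\eps|t),\qquad A_\eps(z)=J_\eps^{-1}D(\eps z)J_\eps,$$
and let $A_0(z)$ be the translation by $z$. Since $A_\eps(z)$ acts on $\C$ by $w\mapsto e^{\eps z}w+(e^{\eps z}-1)/\eps$, it depends continuously on $(\eps,z)\in\C^2$. We use Thurston's deformation theorem in the following form; see \cite{Th1}, \cite[\S4]{NZ} and \cite[Appendix B]{BP}.

\begin{thm}\label{Dehn}
Let $T_1,\dots,T_k$ be the boundary tori of $N$, and let $(a_j,b_j)$ be a basis of $\pi_1T_j$. For $\eps$ near $0$ in $\C^k$ there are representations $\rho_\eps:\pi_1N\to PSL_2\C$ and elements $g_j(\eps)\in PSL_2\C$, continuous in $\eps$, and holomorphic functions $\tau_j(\eps)$, such that $\rho_0$ is the holonomy of the complete oriented structure and
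$$g_j\rho_\eps(a_j)g_j^{-1}=A_{\eps_j}(1),\qquad g_j\rho_\eps(b_j)g_j^{-1}=A_{\eps_j}(\tau_j(\eps)).$$
\end{thm}

The number $\tau_j(0)$ is the cusp shape. Its imaginary part is non-zero, and its sign is determined by whether $(a_j,b_j)$ is a positive basis for the boundary orientation.

\subsection{Peak domains and sparse surfaces}\label{peaks}
A properly embedded two-sided surface $\Sigma\subset N$ is \emph{admissible} if it meets every boundary torus and each component is quasi-Fuchsian with non-empty boundary. We isotope $\Sigma$ so that it is totally geodesic in the cusps.

Choose disjoint cusp neighbourhoods. Their lifts are horoballs. For each of them we use coordinates in which it is $\{t\ge h\}$ and the boundary slope of $\Sigma$ is a real translation. The preimage of $\Sigma$ meets the horoball in vertical half-planes $\{\im w=\eta,\ t\geq h\}$, which we call \emph{sheets}. To a sheet we attach the closed peak domain
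\begin{equation}\label{peak}
\{(w,t)\mid(\im w-\eta)^2+t^2\ge h^2\}.
\end{equation}

Let $\widetilde\Sigma$ be a component of the preimage of $\Sigma$, with stabiliser $H$. Since $H$ is quasi-Fuchsian, the sheets of $\widetilde\Sigma$ correspond bijectively to the parabolic fixed points of $H$. In particular $\widetilde\Sigma$ has at most one sheet in each horoball. We always take the cusp neighbourhoods so small that the following holds for every $\widetilde\Sigma$.
\begin{itemize}
\item[(P)] The peak domains of the sheets of $\widetilde\Sigma$ are pairwise disjoint and miss the limit set $\Lambda(H)$. Each of them meets $\widetilde\Sigma$ only in its own sheet.
\end{itemize}
The first part can be arranged because $H$ is geometrically finite; see \cite{Bow} or \cite[\S2]{LOW}. For the second, note that $\widetilde\Sigma$ lies within bounded distance of the convex hull of $\Lambda(H)$. Hence $\im w$ is bounded on the part of $\widetilde\Sigma$ below the original horosphere, and this part misses (\ref{peak}) once $h$ is large. Only finitely many orbits of sheets have to be considered.

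\begin{defi}
An admissible surface is \emph{sparse} if, for some cusp neighbourhoods satisfying (P), any two distinct sheets in the same horoball satisfy $|\eta-\eta'|\ge3h$.
\end{defi}

This does not depend on the choice of coordinates. The preimage of a sparse surface in a finite cover is sparse.

\section{Building blocks}
In this section we construct M\"obius structures with prescribed boundary values on collars, on hyperbolic pieces and on Seifert pieces.

Let $0<\delta<\pi/2$, and let $X\subset\R$ be a non-empty discrete set invariant under translation by some $\theta\ne0$. A \emph{gap} of $X$ is an interval between consecutive points, or its length. Consider the curve on $S^2$ which travels along the parallel of latitude $\delta$ and, whenever its continuously measured longitude reaches a point $x\in X$, runs once round the circle of radius $\delta$ centred at the point of the equator with longitude $x$. This circle is tangent to the parallel, and it is traversed so that the curve is $C^1$. We call this a \emph{looped curve}. We parametrise it with constant speed as $c:\R\to S^2$ so that
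$$c(r+1)=D(i\theta)c(r),$$
one unit of $r$ corresponding to one period $\theta$ of $X$. Its \emph{outer side} is north of the parallel and outside the small circles. The other side is its \emph{inner side}.

\begin{defi}\label{looped}
Let $\re\eps>0$ and $\tau\in\C\setminus\R$. Define real numbers $s_0$ and $\theta$ by $\eps\tau=s_0\eps+i\theta$, so that
\begin{equation}\label{theta}
s_0=\frac{\re(\eps\tau)}{\re\eps},\qquad \theta=\frac{|\eps|^2\im\tau}{\re\eps}.
\end{equation}
Let $c$ be the looped curve given by $\theta$, $X$ and $\delta$. The \emph{looped torus} with parameters $(\eps,\tau,X,\delta)$ is the boundary value on $\R^2/\Z^2$ given by
$$(s,r)\longmapsto D\big((s+s_0r)\eps\big)c(r).$$
Its holonomy sends $a=(1,0)$ to $D(\eps)$ and $b=(0,1)$ to $D(\eps\tau)$.
\end{defi}

This map is an immersion by (\ref{flow}), and it inherits an outer and an inner side from $c$. Its lift to $\R^2/m\Z^2$, with the basis $(ma,mb)$, is the looped torus with parameters $(m\eps,\tau,X,\delta)$.

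\begin{pro}\label{collar}
Let $0<\kappa\le1$ and $0<\varphi<\pi/2$, and put $\mu=\min\{\kappa/13,\varphi\}$. Call a looped torus \emph{fine} if $|\theta|\ge\kappa$, the set $X/\theta\Z$ has an even number of points, and every gap lies in $(2\delta,\mu)$. Then the following hold.
\begin{enumerate}
\item Given a fine looped torus, $T^2\times[0,1]$ has a M\"obius structure which lies on the outer side of this torus at one end. At the other end it has the boundary value $(s,r)\mapsto D(\eps(s+\tau r))x_\varphi$, with the same holonomy, and lies on the side of lower latitude.
\item Suppose that two fine looped tori have parameters $(\eps,\tau_j,X_j,\delta_j)$, $j=1,2$, where
$$\im\tau_1>0>\im\tau_2,\qquad \eps(\tau_1-\tau_2)=4\pi i.$$
Then $T^2\times[0,1]$ has a M\"obius structure which has these two boundary values and lies on the outer side of both.
\end{enumerate}
In both cases the bases $(a,b)$ at the two ends correspond under the product structure.
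\end{pro}

\begin{proof}
We first construct an annulus with a spherical metric. By a \emph{polygon} we mean a hemisphere, labelled northern or southern, whose boundary circle is divided into sides by finitely many vertices. Any positive side lengths with sum $2\pi$ can occur. We glue northern polygons to southern ones isometrically along sides, and call the remaining sides \emph{free}.

In case (2) the two tori have the same $s_0$, and $\theta_1-\theta_2=4\pi$. Put $\ell_j=|\theta_j|$, so that $\ell_1+\ell_2=4\pi$. The numbers $m_j=\min\{\ell_j,2\pi\}$ satisfy $m_1+m_2\ge2\pi+\kappa$. Since $2\mu<\kappa/6$, the circle $\R/\theta_j\Z$ contains an arc which is a union of an odd number of gaps of $X_j$ and whose length $p_j$ satisfies
$$m_j-\kappa/3\le p_j\le m_j-\kappa/6.$$
The complementary arc is also a union of an odd number of gaps. Put $q=(p_1+p_2-2\pi)/2$, so that $q\ge\kappa/6$. Take a northern and a southern polygon whose sides, in cyclic order, have the lengths
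$$(\ell_1-p_1,\ q,\ \ell_2-p_2,\ q)\quad\text{and}\quad(2\pi-p_1,\ q,\ 2\pi-p_2,\ q)$$
respectively. Both sums are $2\pi$. Glue them along the sides of length $q$ to form an annulus in which the sides with index $j$ make up the $j$-th boundary circle. To the side of length $2\pi-p_j$ glue a northern polygon with two sides, of lengths $2\pi-p_j$ and $p_j$. The $j$-th boundary circle now consists of two free sides of northern polygons, of lengths $p_j$ and $\ell_j-p_j$. We identify them with the two arcs of $\R/\theta_j\Z$ chosen above.

In case (1) we start instead from the universal cover of the band between the latitudes $0$ and $\varphi$, divided by the translation $\theta$ of the longitude. We treat it as a northern piece whose equatorial boundary $\R/\theta\Z$ is free.

To \emph{bubble} a gap of length $p$ on the free boundary, we make its endpoints vertices and glue to it a southern polygon with sides $p$ and $2\pi-p$. To the second side of that polygon we glue a northern polygon with sides $2\pi-p$ and $p$. The surface is still an annulus, and the gap has been replaced by a new free side of the same length. In case (1) we bubble every second gap. In case (2) we bubble the second, fourth, \dots\ gaps of each of the four free sides.

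In the resulting annulus the free sides are exactly the gaps, and they all belong to northern pieces. At each vertex exactly three corners meet: a northern, a southern and a northern one, in this order. Give each vertex and each free side the radius $\delta$ of its boundary circle. Every glued side is longer than the sum of the radii of its endpoints. Indeed, it is a gap, or else its length is at least $\kappa/6>\mu$, while all radii are less than $\mu/2$.

From each piece we now remove the open neighbourhoods, of these radii, of its vertices and free sides. Within one piece, neighbourhoods separated by glued sides have disjoint closures, and each glued side retains a segment. So what remains is again an annulus, which we call $A$. Along a free side its boundary follows the parallel of latitude $\delta$. Around a vertex it follows a quarter, a half and a quarter of a circle of radius $\delta$, in the three pieces meeting there. These arcs make one full loop, after which the boundary continues along the parallel in the same direction.

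Let $d:\widetilde A\to S^2$ be a developing map of the spherical metric which sends northern pieces to the northern hemisphere. Its holonomy preserves that hemisphere and the orientation, so it consists of rotations about the poles. By the preceding paragraph, each truncated boundary line develops to the prescribed looped curve, up to such a rotation, with $A$ on its outer side. In case (2) both boundary lines run in the same direction of longitude when they are given the boundary orientation, since $A$ lies to the north of both parallels. The two boundary orientations are opposite in $H_1(A)$. Thus a generator $\beta$ of $\pi_1A$ advances the longitude by $\ell_1=\theta_1$ on the first line and by $-\ell_2=\theta_2$ on the second. In case (1) we choose $\beta$ to advance it by $\theta$ on both lines.

Finally, let $\Z^2$ act on $\R\times\widetilde A$ by
$$a(s,y)=(s+1,y),\qquad b(s,y)=(s+s_0,\beta y).$$
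The quotient is $T^2\times[0,1]$. The map $(s,y)\mapsto D(s\eps)d(y)$ is an immersion by (\ref{flow}). It is equivariant for $a\mapsto D(\eps)$ and $b\mapsto D(\eps\tau)$; in case (2) note that $D(\eps\tau_1)=D(\eps\tau_2)$. Rotations about the poles commute with every $D(\zeta)$, so the boundary values are the required ones.
\end{proof}

We next show that hyperbolic pieces can be given looped boundary.

\begin{pro}\label{hyperbolic}
Let $N$ be as in Theorem \ref{Dehn}, and suppose that it contains a sparse admissible surface $\Sigma$ with slope $a_j$ on $T_j$ for each $j$. Let $\eps$ run through a sequence tending to $0$ in $(\C\setminus\{0\})^k$ such that $\arg\eps_j\to\alpha_j\in(-\pi/2,\pi/2)$. Then, for all but finitely many terms, $N$ has a M\"obius structure with the following properties.
\begin{enumerate}
\item The boundary value on $T_j$, in the basis $(a_j,b_j)$, is a looped torus with parameters $(\eps_j,\tau_j(\eps),X_j,\delta_j)$, and $N$ lies on its inner side.
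\item All gaps of $X_j$ exceed $2\delta_j$, and the largest gap tends to $0$ along the sequence.
\end{enumerate}
\end{pro}

\begin{proof}
We omit the index $j$ when working at one cusp, and use the coordinates given by $g_j(0)$. Put
$$\nu=ie^{-i\alpha},\qquad R=h/\cos\alpha.$$
As $\im\nu=\cos\alpha>0$, every $w\in\C$ is uniquely of the form $s+\nu y$ with $s,y\in\R$. The sheets are given by equations $y=y_l$, $l\in\Z$, and sparseness says that distinct $y_l$ differ by at least $3R$. The set $\{y_l\}$ is invariant under translation by $Y=\im\tau(0)/\cos\alpha$.

We regard $N$ and $\Sigma$ as truncated at the horospheres $t=R$. To the sheet $y=y_l$ we attach the open set
$$U=\{(s+\nu y,t)\mid (y-y_l)^2+t^2>R^2\}.$$
It is contained in the peak domain (\ref{peak}), and it meets the sheet in the part where $t>R$. We define these sets $\Gamma$-equivariantly for all sheets.

Let $\Sigma_0$ be a component of $\Sigma$, and $\widetilde\Sigma$ a lift of it with stabiliser $H$. Remove from $\bar\R^3\setminus\Lambda(H)$ the sets $U$ belonging to the sheets of $\widetilde\Sigma$, and let $L$ be the quotient of the remainder by $H$. By (P), $L$ is a M\"obius manifold in which the truncated surface $\Sigma_0$ is properly embedded.

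\begin{cl}
The manifold $L$ is a product $\Sigma_0\times S^1$ in which the given copy of $\Sigma_0$ is a slice, and the circle factor has trivial holonomy.
\end{cl}

\begin{proof}
Let $L^+$ be the image in $L$ of the region $t\ge0$. This is the Kleinian manifold of the quasi-Fuchsian group $H$ with standard neighbourhoods of its cusps removed. Hence it is a product $\Sigma_0\times[0,1]$, whose two ends come from $t=0$ and whose vertical annuli come from the frontiers of the sets $U$; see \cite{Mar}. The given copy of $\Sigma_0$ carries $\pi_1L^+$, and its boundary consists of one core curve of each vertical annulus. By \cite[Proposition 3.1]{Wal} it is isotopic to a slice. The reflection $t\mapsto-t$ commutes with $H$ and preserves the sets $U$. So $L$ is the double of $L^+$ along its two ends. A fibre of the double lifts to the union of an arc and its mirror image, which is a closed curve.
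\end{proof}

Cut both $N$ and $L$ along $\Sigma_0$, and glue each side of the cut in $N$ to the opposite side of the cut in $L$ by the identity. Do this for every component of $\Sigma$. The two sides fit together in $\hyp^3$, so we obtain a M\"obius manifold $N^*$. By the claim we have only inserted products $\Sigma_0\times[0,1]$. Thus $N^*$ is homeomorphic to $N$, and its holonomy is still $\rho_0$.

The boundary value of $N^*$ on $T$ is swept out from a curve $c_0$ in the vertical plane $\{(\nu y,t)\}$ by the real translations $A_0(s)$. This curve follows the line $t=R$ and, at each point $(y_l,R)$, runs once round the tangent circle $(y-y_l)^2+t^2=R^2$. In particular $\partial N^*$ is $C^1$, and $N^*$ lies below the line and inside the circles. Write $\tau(0)=s_*+\nu Y$, and parametrise $c_0$ with constant speed so that $c_0(r+1)=A_0(\nu Y)c_0(r)$. The boundary value is then
$$f_0(s,r)=A_0(s+s_*r)c_0(r).$$

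Now let $s_0$ and $\theta$ be given by (\ref{theta}) for $\eps_j$ and $\tau_j(\eps)$. Then $s_0\to s_*$ and $\theta/(Y|\eps_j|)\to1$. Put
$$X=\{\theta y_l/Y\mid l\in\Z\},\qquad \delta=|\eps_j|R.$$
The gaps of $X$ tend to $0$ and are at least $(3-o(1))\delta$, which gives (2). Let $c$ be the corresponding looped curve.

The similarity $J_{\eps_j}^{-1}$ sends the point of $S^2$ with longitude $|\eps_j|y$ and latitude $|\eps_j|t$ to
$$\left(\frac{e^{i|\eps_j|y}\cos(|\eps_j|t)-1}{\eps_j},\ \frac{\sin(|\eps_j|t)}{|\eps_j|}\right).$$
As a function of $(y,t)$ this converges smoothly on compact sets to $(\nu y,t)$. Hence, with corresponding starting points, $J_{\eps_j}^{-1}c$ converges to $c_0$ in the $C^1$ sense on compact sets. In the same sense,
$$J_{\eps_j}^{-1}D\big((s+s_0r)\eps_j\big)c(r)=A_{\eps_j}(s+s_0r)J_{\eps_j}^{-1}c(r)\longrightarrow f_0(s,r).$$
The map on the left is equivariant for $a\mapsto A_{\eps_j}(1)$ and $b\mapsto A_{\eps_j}(\tau_j(\eps))$. Compose it with $g_j(\eps)^{-1}$ and apply Lemma \ref{deform} to $N^*$ and the representations $\rho_\eps$. This proves (1).
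\end{proof}

We turn to Seifert pieces. Let $F$ be a compact oriented surface with boundary, and $\gamma$ the class of the fibre of $F\times S^1$. For a boundary torus $T$, let $d_T$ be the class of the corresponding oriented boundary curve of $F\times\{\mathrm{pt}\}$.

\begin{defi}\label{datum}
A \emph{datum} on $T$ is a pair $\lambda,\chi\in H^1(T;\R)$ with
$$\lambda(\gamma)=0,\qquad\lambda(d_T)\ne0,\qquad\chi(\gamma)=2\pi,$$
together with one of the following boundary values and sides. Here $v$ ranges over $H_1(T;\R)=\widetilde T$.
\begin{enumerate}
\item \emph{Conical, of latitude $\varphi\in[0,\pi/2)$}: the map $v\mapsto D(\lambda(v)+i\chi(v))x_\varphi$, with holonomy $D(\lambda+i\chi)$, and the side of higher latitude.
\item \emph{Clifford}: the map $v\mapsto(e^{i\lambda(v)},e^{i\chi(v)})/\sqrt2$ to the unit sphere of $\C^2$, with holonomy the corresponding diagonal rotations, and the side $|z_1|\ge|z_2|$. We identify this sphere conformally with $\bar\R^3$.
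\end{enumerate}
The \emph{size} of the datum is $|\lambda(d_T)|$. Given data on all boundary tori, their \emph{twist} is $e=\sum_T\chi_T(d_T)$.
\end{defi}

In either model, a change of sign of $\lambda$ or of $\chi$ is effected by a M\"obius reflection which preserves the side. At latitude $0$ the reflection $t\mapsto-t$ fixes the boundary value and exchanges the sides.

\begin{lem}\label{twist}
The following hold.
\begin{enumerate}
\item Let $F$ have a hyperbolic metric in which each boundary curve is obtained by removing either a collar of width $u\ge0$ from a boundary geodesic, or a disc of radius $\operatorname{arsinh}1$ about a cone point. In the first case prescribe a conical datum with $\tan\varphi=\sinh u$ whose size is the length of the geodesic. In the second prescribe a Clifford datum whose size is the cone angle. If the twist is zero, these data are realised by a M\"obius structure on $F\times S^1$.
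\item Let $F_*$ be a torus with two holes. There is $e_*>0$ such that every number in $[-e_*,e_*]$ is the twist of conical data of latitude $0$ realised on $F_*\times S^1$.
\end{enumerate}
\end{lem}

\begin{proof}
(1). Regard $\hyp^2$ as the half-plane $\{(r,t)\mid r>0\}$. The map
$$\hyp^2\times\R\to\bar\R^3,\qquad((r,t),\psi)\mapsto(re^{i\psi},t)$$
is a conformal immersion, under which isometries of $\hyp^2$ and translations of $\R$ become M\"obius transformations. Since the twist is zero, there is a closed $1$-form $\omega$ on $F$ which has constant density and period $\chi_T(d_T)$ on each boundary curve. Let $d_F$ be the developing map of $F$. With $S^1=\R/2\pi\Z$, we develop $F\times S^1$ into $\hyp^2\times\R$ by
$$(x,\psi)\longmapsto\Big(d_F(x),\ \psi+\int^x\omega\Big).$$
The curve at distance $u$ from the geodesic $t=0$ is the ray of latitude $\varphi$, so we obtain the conical data. In the unit sphere of $\C^2$, the same conformal identification has $\psi=\arg z_2$, and the polar coordinates on $\hyp^2$ are $\operatorname{arsinh}(|z_1|/|z_2|)$ and $\arg z_1$. This gives the Clifford data.

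(2). Give $F_*$ a metric with geodesic boundary curves $d_1,d_2$, and apply (1) with $\chi_1(d_1)=1$ and $\chi_2(d_2)=-1$. The holonomy $\rho$ kills the fibre, so it is a representation of the free group
$$\pi_1F_*=\langle x,y,d_1,d_2\mid[x,y]d_1d_2=1\rangle$$
in $G=SO_0(4,1)$. The element $\rho(d_j)$ is conjugate to $D(\zeta_j)$, where $\re\zeta_j\ne0$, $\im\zeta_1=1$ and $\im\zeta_2=-1$. These elements have distinct eigenvalues. So for $\rho'$ near $\rho$, the element $\rho'(d_j)$ is conjugate to $D(\zeta_j')$, where $\zeta_j'$ and the conjugating element vary continuously. By Lemma \ref{deform}, every $\rho'$ in a connected neighbourhood $V$ of $\rho$ is the holonomy of a structure realising conical data of latitude $0$ with $\lambda_j(d_j)+i\chi_j(d_j)=\zeta_j'$. The twist is the continuous function $e(\rho')=\im(\zeta_1'+\zeta_2')$.

Suppose that $e$ vanishes on $V$. For $g\in G$ put $P_g(z)=\det(z-g)/(z-1)$. The roots of $P_{D(\zeta)}$ are $e^{\pm\re\zeta}$ and $e^{\pm i\im\zeta}$. Therefore the resultant of $P_{\rho'(d_1)}$ and $P_{\rho'(d_2)}$ vanishes on $V$, and by analyticity on the whole connected space $G^3$ of representations. However, every element of $PSL_2\C$ is a commutator, so $\rho'(d_1)$ and $\rho'(d_2)$ can be any two elements of the form $D(\zeta)$. For general choices the two polynomials have no common root. This contradiction shows that $e(V)$ contains a non-degenerate interval with one endpoint $0$. Reversing the orientation of $F_*$ changes the sign of the twist, which completes the proof.
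\end{proof}

\begin{pro}\label{Seifert}
For every $C\ge1$ there are $\varphi\in(0,\pi/2)$ and $g_0$ with the following property. Let $F$ be connected, with $k\ge1$ boundary components and genus at least $g_0k$. On each boundary torus of $F\times S^1$ prescribe either a conical datum of latitude $\varphi$ and size at most $C$, or a Clifford datum of size at most $2\pi$. If the twist satisfies $|e|\le Ck$, then the data are realised by a M\"obius structure.
\end{pro}

\begin{proof}
By the collar lemma there is $u>0$ such that, in any compact hyperbolic surface with geodesic boundary, the boundary geodesics of length at most $C$ have disjoint embedded closed collars of width $u$, missing the rest of the boundary. Define $\varphi$ by $\tan\varphi=\sinh u$.

For $0<\beta\le2\pi$, arrange sixteen hyperbolic triangles with angles $\beta/16$, $\pi/4$, $\pi/2$ into a regular right-angled octagon with a central cone point of angle $\beta$. Its inradius $r$ satisfies
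$$\cosh r=\frac{\cos(\pi/4)}{\sin(\beta/16)}>\sqrt2,$$
so $r>\operatorname{arsinh}1$. Glue the first side to the fifth and the third to the seventh, orientably, and remove the disc of radius $\operatorname{arsinh}1$ about the cone point. The result $F_\beta$ is a torus with two holes, one of which has geodesic boundary.

Put $n=\lceil Ck/e_*\rceil$. If $g_0$ is large in terms of $C$, we can cut $F$ into the following parts: a copy of $F_\beta$ adjacent to each boundary curve carrying a Clifford datum of size $\beta$; $n$ disjoint copies of $F_*$ in the interior; and a connected remainder $F'$ of negative Euler characteristic.

On each $F_\beta\times S^1$ use Lemma \ref{twist}(1), with the given Clifford datum and with the conical datum of latitude $0$ which makes the twist zero. On each $F_*\times S^1$ use Lemma \ref{twist}(2) with twist $e/n$. Together with the given conical data, these choices prescribe data on all boundary tori of $F'\times S^1$. Each cutting curve receives opposite orientations from its two sides, so twists add, and the twist on $F'\times S^1$ is $e-n(e/n)=0$.

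Give $F'$ a hyperbolic metric whose boundary geodesics have the prescribed sizes as lengths, and remove the collars of width $u$ along $\partial F'\cap\partial F$. Lemma \ref{twist}(1) realises the data on $F'\times S^1$. Using the reflections described after Definition \ref{datum}, we can join all the parts by Lemma \ref{glue}.
\end{proof}

\section{The Existence Theorem}
The following lemma provides a cover in which the hypotheses of Proposition \ref{hyperbolic} hold with the same slope on both sides of each torus.

\begin{lem}\label{key}
Every closed orientable irreducible non-geometric $3$-manifold has a prepared finite cover $M$ for which the following hold.
\begin{enumerate}
\item Each JSJ torus $T$ adjacent to a hyperbolic piece carries a primitive class $a_T$ which is not parallel to the fibre of an adjacent Seifert piece.
\item Each hyperbolic piece contains a sparse admissible surface whose slope on each boundary torus $T$ is $a_T$.
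\end{enumerate}
\end{lem}

\begin{proof}
Start with any prepared cover $M$. We may assume that it has a hyperbolic piece. By Theorems \ref{covers} and \ref{facts}(1), after passing to a further cover we may assume that $M$ fibres over the circle, and that each hyperbolic piece $N$ has a non-zero integral class $\upsilon_N\in H^1(N)$ which vanishes on $\partial N$.

(1). Let $\xi\in H^1(M;\Z)$ be the class of the fibration. Since $\pi_1M$ is not solvable, $\ker\xi$ is the group of a closed hyperbolic surface, and so contains no $\Z^2$. Hence $\xi$ is non-zero on every JSJ torus. It is also non-zero on the fibre of every piece $F\times S^1$, since otherwise the fibre and a non-trivial commutator in $\pi_1F$ would generate a $\Z^2$ in $\ker\xi$. We let $a_T$ generate the kernel of $\xi$ on $H_1(T)$.

(2). Fix a hyperbolic piece $N$.

\begin{cl}
$N$ contains an oriented admissible surface $\Sigma$ with slopes $a_T$ whose dual class is non-zero on every boundary torus.
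\end{cl}

\begin{proof}
All classes $\xi|_N+s\upsilon_N$ have the same restriction to $\partial N$. If $\xi|_N$ lies in an open fibred cone, then this line meets the frontier of the cone at a rational point, since the closed cone is rational polyhedral and contains no line. In any case, we obtain a non-fibred integral class $\xi'$ whose restriction to $\partial N$ is a non-zero multiple of that of $\xi$. Let $\Sigma$ be a dual surface as in Theorem \ref{facts}(2). It meets each boundary torus $T$, in curves of slope $a_T$.

Suppose that $\Sigma$ has an accidental parabolic. The class $\xi'$ vanishes on it, so it is homotopic to a multiple of some $a_T$, which we take disjoint from $\partial\Sigma$. Make the homotopy transverse to $\Sigma$ and remove inessential circles of intersection. Starting from $\partial N$, stop at the first circle which is not peripheral in $\Sigma$, and slide the preceding circle, if there is one, along $\Sigma$ to $\partial N$. This gives an essential singular annulus in $N$ cut along $\Sigma$. By the annulus theorem \cite[Chapters VIII and IX]{Jaco}, there is an embedded annulus from $\partial N\setminus\partial\Sigma$ to an essential non-peripheral curve of $\Sigma$, with interior disjoint from $\Sigma$; compare \cite[\S2]{CLR}.

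Cut $\Sigma$ along that curve and attach two parallel copies of the annulus. The new surface is again dual to $\xi'$, and its components are $\pi_1$-injective and have negative Euler characteristic. It has the same total Euler characteristic as before and two more boundary curves. The number of boundary curves is at most three times the absolute value of the Euler characteristic, so after finitely many steps no accidental parabolic remains.

If a component were a fibre, or cut $N$ into two twisted $I$-bundles, all other components would be parallel to it, and $\xi'$ would be fibred or zero. So all components are quasi-Fuchsian by Theorem \ref{facts}(3). Finally we discard the closed components, which does not change the dual class on $\partial N$.
\end{proof}

\begin{cl}
In some finite cover of $N$, a union of components of the preimage of $\Sigma$ is a sparse admissible surface.
\end{cl}

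\begin{proof}
Fix cusp neighbourhoods satisfying (P). Call two distinct sheets in the same horoball \emph{close} if $|\eta-\eta'|<3h$. There are finitely many $\Gamma$-orbits of close pairs, and the two sheets of a pair belong to distinct lifts $\widetilde\Sigma$ and $\widetilde\Sigma'$. Whenever $\widetilde\Sigma'=g\widetilde\Sigma$ with $g\in\Gamma$, Theorem \ref{facts}(4) gives a normal subgroup $\Gamma'$ of finite index with $g\notin\Gamma'\,\mathrm{Stab}(\widetilde\Sigma)$. Intersecting finitely many such subgroups, we get a regular cover $N_1$ in which close sheets always lie over different components $\Sigma_1,\dots,\Sigma_r$ of the preimage of $\Sigma$.

The class dual to $\Sigma_1\cup\dots\cup\Sigma_r$ vanishes on each $\Sigma_i$ and is non-zero on each boundary torus of $N_1$. For a large prime $p$, its reduction modulo $p$ defines a $p$-fold cyclic cover $N_2$ of $N_1$. Each $\Sigma_i$ has $p$ homeomorphic lifts, and each boundary torus has connected preimage. A lift of $\Sigma_i$ has sheets close to those of at most $K$ other lifts, where $K$ does not depend on $p$. If $p>rK$, we can choose one lift of each $\Sigma_i$ in turn so that no two chosen lifts have close sheets. Their union is sparse. It meets every boundary torus of $N_2$, because that torus is the whole preimage of a torus met by some $\Sigma_i$.
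\end{proof}

By Theorem \ref{covers}(1) there is a finite cover of $M$ whose hyperbolic pieces factor through the covers just constructed. We lift the slopes and the surfaces to it, and obtain (1) and (2).
\end{proof}

We can now prove the main theorem.

\begin{thm}\label{main}
Let $M$ be a closed connected orientable $3$-manifold. Then the following hold.
\begin{enumerate}
\item If $M$ is irreducible and not geometric, then some finite cover of $M$ has a M\"obius structure.
\item If $M$ is prime, then some finite cover of $M$ has a M\"obius structure if and only if $M$ is modelled on neither Nil nor Sol.
\item If no prime summand of $M$ is modelled on Nil or Sol, then some finite cover of $M$ has a M\"obius structure.
\end{enumerate}
\end{thm}

\begin{proof}[Proof of (1)]
We may assume that $M$ is as in Lemma \ref{key}. By Theorem \ref{covers}(1), there are $m$-characteristic covers $M_m$ for a sequence of even integers $m\to\infty$. We shall show that $M_m$ has a M\"obius structure when $m$ is large.

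For each JSJ torus $T$ adjacent to a hyperbolic piece, complete $a_T$ to a basis $(a_T,b_T)$ and introduce one complex parameter $\eps_T$. We use it in Theorem \ref{Dehn} for each hyperbolic side of $T$. Define a holomorphic function $\sigma_T$ of the collection $\eps=(\eps_T)$ as follows.

\smallskip
\noindent{\bf Case 1}\quad Both sides of $T$ are hyperbolic.

The two sides induce opposite orientations on $T$. So we can number their functions $\tau_1,\tau_2$ in such a way that $\im\tau_1(0)>0>\im\tau_2(0)$. Put $\sigma_T=(\tau_1-\tau_2)/2$.

\smallskip
\noindent{\bf Case 2}\quad One side of $T$ is a Seifert piece.

Its fibre is $\pm(pa_T+qb_T)$ with $q\ne0$. Let $\tau$ be the function of the hyperbolic side, choose the sign of $(p,q)$ so that $q\im\tau(0)>0$, and put $\sigma_T=p+q\tau$.
\smallskip

In both cases $\im\sigma_T(0)>0$. The map $\eps\mapsto(\eps_T\sigma_T(\eps))_T$ therefore has invertible derivative at $0$. Hence, for large $m$, the system
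\begin{equation}\label{match}
m\,\eps_T\,\sigma_T(\eps)=2\pi i\qquad\text{for all }T
\end{equation}
has a solution $\eps=\eps(m)$ tending to $0$. Moreover $m\eps_T\to2\pi i/\sigma_T(0)$, and this limit has positive real part. So Proposition \ref{hyperbolic} applies to every hyperbolic piece of $M$. We lift the resulting structures to the hyperbolic pieces of $M_m$.

Their boundary values are looped tori with parameters $(m\eps_T,\tau,X,\delta)$. By (\ref{theta}) and (\ref{match}), the period of such a torus is
$$\theta=\frac{2\pi\im\tau(\eps)}{\im\sigma_T(\eps)},$$
which tends to a non-zero limit. Fix $\kappa\in(0,1]$ smaller than the absolute values of all these limits. The number of points of $X/\theta\Z$ is a multiple of $m$, hence even. The gaps exceed $2\delta$ and tend to $0$. Thus, for any fixed $\varphi$, all these looped tori are fine when $m$ is large.

Next we prescribe data on the boundary tori of each Seifert piece of $M_m$. Let $\gamma$ be its fibre, and $\widehat T$ a boundary torus lying over $T$. If the piece across $\widehat T$ is hyperbolic, define a real linear map $Z:H_1(\widehat T;\R)\to\C$ by
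$$Z(ma_T)=m\eps_T,\qquad Z(mb_T)=m\eps_T\tau(\eps).$$
It is an isomorphism, and $Z(\gamma)=\pm2\pi i$ by (\ref{match}). We take the conical datum $\lambda=\re Z$, $\chi=\pm\im Z$, whose latitude will be fixed below. If the piece across $\widehat T$ is Seifert, with fibre $\gamma'$, we take the Clifford datum defined by
$$\lambda(\gamma)=0,\quad\lambda(\gamma')=2\pi,\qquad\chi(\gamma)=2\pi,\quad\chi(\gamma')=0.$$
Its size is $2\pi$ divided by the absolute value of the intersection number of $\gamma$ and $\gamma'$, so it is at most $2\pi$.

\begin{cl}
There is $\varphi\in(0,\pi/2)$ such that, for large $m$, these data, with latitude $\varphi$, are realised on every Seifert piece of $M_m$.
\end{cl}

\begin{proof}
Let $F\times S^1$ be such a piece, with $k$ boundary tori, covering a piece $F_0\times S^1$ of $M$. Its fibre covers the fibre below with degree $m$, and the induced cover $F\to F_0$ has degree $m$ on each boundary curve. Comparing Euler characteristics, we see that the genus of $F$ divided by $k$ tends to infinity with $m$, uniformly over the pieces.

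Each class $\lambda$ or $\chi$ above is $1/m$ times the pull-back of a class $\lambda_T$ or $\chi_T$ on $T$, and these classes converge as $m\to\infty$. The class $d_{\widehat T}$ projects to $\pm md_T$ modulo the fibre. Hence the sizes are the bounded numbers $|\lambda_T(d_T)|$.

Let $\chi_0\in H^1(F_0\times S^1;\R)$ take the value $2\pi$ on the fibre. Its pull-back vanishes on $\sum d_{\widehat T}$, which is a boundary, and $\chi_T-\chi_0$ vanishes on the fibre. So the twist is
$$e=\sum_{\widehat T}\pm(\chi_T-\chi_0)(d_T).$$
This is a sum of $k$ bounded terms. Proposition \ref{Seifert} therefore applies with a constant $C$ independent of $m$, and gives $\varphi$.
\end{proof}

It remains to join the pieces. Take $m$ large, and let $\widehat T$ be a JSJ torus of $M_m$.

If both sides are hyperbolic, then (\ref{match}) reads $m\eps_T(\tau_1-\tau_2)=4\pi i$. We insert the collar of Proposition \ref{collar}(2). It lies on the outer sides of the two looped tori, while the hyperbolic pieces lie on the inner sides.

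If just one side is hyperbolic, we insert the collar of Proposition \ref{collar}(1). Its other boundary value is $v\mapsto D(Z(v))x_\varphi$, which is also that of the Seifert piece. The collar lies on the side of lower latitude, and the Seifert piece on the side of higher latitude.

If both sides are Seifert, the two data are obtained from each other by exchanging $\lambda$ and $\chi$. The M\"obius transformation $(z_1,z_2)\mapsto(z_2,z_1)$ identifies the two boundary values and puts the pieces on opposite sides.

Inserting product collars which respect the bases does not change the manifold. By Lemma \ref{glue}, $M_m$ has a M\"obius structure.
\end{proof}

\begin{proof}[Proof of (2)]
A finite cover of a Nil or Sol manifold has the same geometry, so it has no M\"obius structure by \cite{Gol1}. Conversely, by (1) it is enough to consider geometric $M$. The metrics of $S^3$, $\R^3$, $\hyp^3$, $S^2\times\R$ and $\hyp^2\times\R$ are conformally flat. A manifold modelled on $\widetilde{SL_2\R}$ is finitely covered by a circle bundle over a closed hyperbolic surface, to which Theorem \ref{Kapovich} applies.
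\end{proof}

\begin{proof}[Proof of (3)]
Let $M=M_1\#\cdots\#M_r$ be the prime decomposition. By (2), each $M_i$ has a finite cover $M_i'$ with a M\"obius structure, and we may take it to be regular, with deck group $Q_i$. The kernel of $\pi_1M\to Q_1\times\dots\times Q_r$ defines a finite cover which is a connected sum of copies of the $M_i'$ and of $S^2\times S^1$. This has a M\"obius structure by \cite{Kul}.
\end{proof}

\begin{rem}
We do not assert the converse of (3). Goldman's obstruction concerns closed manifolds with solvable fundamental group, and it does not apply to a summand of a non-trivial connected sum.
\end{rem}

\section{Applications}
We finish with three families of manifolds which are not covered by Theorem \ref{Kapovich}.

\begin{exa}
Let $N_1$ and $N_2$ be exteriors of hyperbolic knots in $S^3$, and glue them by any homeomorphism of their boundaries. The result is irreducible and not geometric, so it has a conformally flat finite cover by Theorem \ref{main}(1).
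\end{exa}

For instance, take two copies of the exterior of the figure-eight knot and exchange meridians with longitudes. The cusp is a rectangle in which the longitude is $2\sqrt3$ times as long as the meridian. Thus the gluing map is not a similarity, nor is any of its lifts, and the two complete hyperbolic structures cannot be joined directly in any cover.

\begin{exa}
Glue the orientable twisted $I$-bundle over the Klein bottle to the exterior of a hyperbolic knot by any homeomorphism. This is a gluing of a Euclidean piece to a hyperbolic one. A double cover consists of two copies of the knot exterior, and the preceding example gives a conformally flat finite cover.
\end{exa}

\begin{exa}
Let $M$ be the mapping torus of an orientation-preserving homeomorphism of a closed orientable surface of genus at least two. Then $M$ is irreducible, and $\pi_1M$ contains a non-abelian free group, so $M$ is modelled on neither Nil nor Sol. By Theorem \ref{main}(2), $M$ has a conformally flat finite cover. This includes the reducible monodromies with two adjacent pseudo-Anosov components.
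\end{exa}

\begin{thebibliography}{99}
\bibitem{Agol} I. Agol, Criteria for virtual fibering, \emph{J. Topol.} 1 (2008), 269--284.
\bibitem{AFW} M. Aschenbrenner, S. Friedl and H. Wilton, \emph{3-manifold groups}, European Mathematical Society, 2015.
\bibitem{BP} M. Boileau and J. Porti, \emph{Geometrization of 3-orbifolds of cyclic type}, Ast\'erisque 272, 2001.
\bibitem{Bon} F. Bonahon, Bouts des vari\'et\'es hyperboliques de dimension 3, \emph{Ann. of Math.} 124 (1986), 71--158.
\bibitem{Bow} B. H. Bowditch, Geometrical finiteness for hyperbolic groups, \emph{J. Funct. Anal.} 113 (1993), 245--317.
\bibitem{CEG} R. D. Canary, D. B. A. Epstein and P. Green, Notes on notes of Thurston, in \emph{Analytical and geometric aspects of hyperbolic space}, London Math. Soc. Lecture Note Ser. 111, 1987, 3--92.
\bibitem{CLR} D. Cooper, D. D. Long and A. W. Reid, Essential closed surfaces in bounded 3-manifolds, \emph{J. Amer. Math. Soc.} 10 (1997), 553--563.
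\bibitem{DLW} P. Derbez, Y. Liu and S. Wang, Chern--Simons theory, surface separability, and volumes of 3-manifolds, \emph{J. Topol.} 8 (2015), 933--974.
\bibitem{GKM} D. Gallo, M. Kapovich and A. Marden, The monodromy groups of Schwarzian equations on closed Riemann surfaces, \emph{Ann. of Math.} 151 (2000), 625--704.
\bibitem{Gol1} W. M. Goldman, Conformally flat manifolds with nilpotent holonomy and the uniformization problem for 3-manifolds, \emph{Trans. Amer. Math. Soc.} 278 (1983), 573--583.
\bibitem{Gol2} W. M. Goldman, Projective structures with Fuchsian holonomy, \emph{J. Differential Geom.} 25 (1987), 297--326.
\bibitem{GLT} M. Gromov, H. B. Lawson and W. Thurston, Hyperbolic 4-manifolds and conformally flat 3-manifolds, \emph{Publ. Math. IH\'ES} 68 (1988), 27--45.
\bibitem{Jaco} W. Jaco, \emph{Lectures on three-manifold topology}, CBMS Regional Conf. Ser. in Math. 43, 1980.
\bibitem{Kap1} M. Kapovich, Flat conformal structures on 3-manifolds, I: the existence problem, \emph{J. Differential Geom.} 38 (1993), 191--215.
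\bibitem{Kap2} M. Kapovich, Kleinian groups in higher dimensions, in \emph{Geometry and dynamics of groups and spaces}, Progr. Math. 265, Birkh\"auser; arXiv:math/0701370.
\bibitem{Kui} N. H. Kuiper, Hyperbolic 4-manifolds and tesselations, \emph{Publ. Math. IH\'ES} 68 (1988), 47--76.
\bibitem{Kul} R. S. Kulkarni, On the principle of uniformization, \emph{J. Differential Geom.} 13 (1978), 109--138.
\bibitem{LOW} L. Li, K. Ohshika and X. Wang, On Klein-Maskit combination theorem in space I, arXiv:math/0611453.
\bibitem{Luo} F. Luo, M\"obius structures on Seifert manifolds, I, \emph{J. Differential Geom.} 42 (1995), 634--664.
\bibitem{Mar} A. Marden, The geometry of finitely generated kleinian groups, \emph{Ann. of Math.} 99 (1974), 383--462.
\bibitem{Mas} B. Maskit, On a class of Kleinian groups, \emph{Ann. Acad. Sci. Fenn. Ser. A I} 442 (1969).
\bibitem{NZ} W. D. Neumann and D. Zagier, Volumes of hyperbolic three-manifolds, \emph{Topology} 24 (1985), 307--332.
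\bibitem{PW} P. Przytycki and D. T. Wise, Mixed 3-manifolds are virtually special, \emph{J. Amer. Math. Soc.} 31 (2018), 319--347.
\bibitem{Th1} W. P. Thurston, \emph{The geometry and topology of three-manifolds}, lecture notes, Princeton University, 1978--1981.
\bibitem{Th2} W. P. Thurston, A norm for the homology of 3-manifolds, \emph{Mem. Amer. Math. Soc.} 59 (1986), no. 339, 99--130.
\bibitem{Wal} F. Waldhausen, On irreducible 3-manifolds which are sufficiently large, \emph{Ann. of Math.} 87 (1968), 56--88.
\bibitem{Wise} D. T. Wise, \emph{The structure of groups with a quasiconvex hierarchy}, Ann. of Math. Stud. 209, Princeton University Press, 2021.
\end{thebibliography}

\end{document}
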